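\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Res}{\mathrm{Res}}
\numberwithin{equation}{section}

\title[Small primes and $p$-ramified Galois groups]{On the generation of $p$-ramified\\ pro-$p$ Galois groups by small primes}
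\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every number field $K$, the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $p$ is generated by the Frobenius elements of the primes of norm at most $y$, for all $p$ outside a set of upper density $O(\exp(-y^{c}))$. In fact, the least such $y$ is bounded on average over $p$. These results are unconditional, whereas the known bound under the generalised Riemann hypothesis is $y=O((\log p)^{2})$. It follows that for most $p$, one fixed finite set of primes contains an inert prime for every $\Z_{p}$-extension of $K$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$ and let $p$ be an odd prime. Let $G_{p}$ be the Galois group of the maximal pro-$p$ extension of $K$ that is unramified outside $p$. This extension contains all the $\Z_{p}$-extensions of $K$, together with the fields that define their classical Iwasawa modules. The group $G_{p}$ is topologically finitely generated. By the Chebotarev density theorem there is therefore a least integer $y=y_{K}(p) \geq 2$ such that $G_{p}$ is generated by Frobenius elements of primes of norm at most $y$. We are concerned with the size of $y_{K}(p)$ when $K$ is fixed and $p$ varies.

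Suppose first that $K=\Q$. Then $y_{\Q}(p)$ is the least positive integer $a$ prime to $p$ such that
\[
a^{p-1} \not\equiv 1 \bmod p^{2}.
\]
Lenstra \cite{Lenstra} showed that $y_{\Q}(p) \ll (\log p)^{2}$. Bourgain, Ford, Konyagin and Shparlinski \cite{BFKS} lowered the exponent to $463/252+\varepsilon$ for all $p$ and to $5/3+\varepsilon$ for almost all $p$, and Shteinikov \cite{Shteinikov} replaced the latter by $3/2+\varepsilon$. The recent preprint \cite{third} shows that more than a third of all primes are non-Wieferich, that is, satisfy $y_{\Q}(p)=2$.

For a general number field there is a further difficulty. The field $\Q$ has only one cyclic extension of degree $p$ unramified outside $p$. A field with $r_{2}$ complex places has at least $p^{r_{2}}$, and a small inert prime is needed in each of them. Thus it is not enough to show that some Fermat quotient is non-zero. One must rule out every linear relation between the Fermat quotients at the $d$ embeddings of $K$, and the coefficients of such a relation may depend on $p$. The generalised Riemann hypothesis implies that $y_{K}(p) \ll (\log p)^{2}$ (see \cite{Bach}), but the heuristics of Gras \cite{Gras} on $p$-adic regulators suggest that $y_{K}(p)$ is bounded for most $p$. In the tame setting, a statement of this kind goes back to Erd\H{o}s \cite{Erdos}, who proved that the least quadratic non-residue modulo $p$ is bounded on average. There, reciprocity turns the splitting of a fixed prime into a congruence condition on $p$. No such description is known for wildly ramified extensions of degree $p$.

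The main result of this article (Theorem \ref{thm:main}) is that for every number field $K$ we have
\[
\#\{ p \leq X : y_{K}(p) > y \} \ll \pi(X) \exp(-y^{c}), \qquad c=\frac{1}{82d^{2}},
\]
uniformly in $X$ and $y$. In particular, $y_{K}(p)$ is bounded on average, and it is bounded outside a set of primes of arbitrarily small upper density. We assume neither Leopoldt's conjecture nor any hypothesis on $L$-functions. We do not prove that the exceptional set has density zero for some fixed $y$, and we make no claim about the $p$-adic regulator of the units of $K$.

The proof runs as follows. If $y_{K}(p)>y$, then class field theory gives a linear relation between the Fermat quotients of all $y$-smooth integers of $K$. From this we construct polynomials over $\Fb$ of degree $O(p)$ whose Taylor expansions at many points are the reductions of power series in characteristic zero. These series depend on $p$ only through the coefficients $\lambda$ of the relation and a Frobenius permutation. The result is a matrix of forms in $\lambda$ that has full rank everywhere in characteristic zero, but loses half of its rank at some point modulo each exceptional prime. Eliminating $\lambda$ bounds the product of these primes.

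Several of the ingredients come from elsewhere. The use of the truncated logarithm, with $t^{p}$ treated as a constant, is taken from Heath-Brown's work on Heilbronn sums \cite{HB}. Our grids of smooth integers come from a counting argument of Erd\H{o}s, Stewart and Tijdeman \cite{EST}. The zero estimate is of a standard type for Fuchsian equations (compare \cite{BB}), and the elimination step is an elementary relative of the criteria for algebraic independence in \cite{Philippon}. Determinants are also used to treat many primes at once, for a single base, in \cite{third} and \cite{largest}.

The layout of the article is as follows. In \S \ref{sec:prelims} we prove the elimination lemma and the zero estimate. In \S \ref{sec:fermat} we express $y_{K}(p)$ in terms of Fermat quotients, and in \S \ref{sec:smooth} we collect what we need about smooth integers. The main theorem is stated in \S \ref{sec:statement}, where it is also reduced to an estimate for dyadic intervals. We prove this estimate in \S \ref{sec:char-p} and \S \ref{sec:char-0}, first modulo $p$ and then over $\C$. In \S \ref{sec:applications} we give applications to $\Z_{p}$-extensions and to algebraic tori.

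\subsection*{Notation and conventions}
The letter $p$ always denotes an odd prime, and generation of profinite groups is meant topologically. Implied constants, and the meaning of `large', depend only on $K$ unless we indicate otherwise. We use the following notation.

\medskip

\begin{tabular}{ll}
$E$ & the normal closure of $K$ in $\C$\\
$\sigma_{1},\ldots,\sigma_{d}$ & the embeddings of $K$ into $E$\\
$\|x\|$ & $\max_{i} |\sigma_{i}(x)|$, for $x \in K$\\
$h_{K}$ & the class number of $K$\\
$U_{p}$ & the group $(\cO_{K} \otimes \Z_{p})^{\times}$\\
$W$ & the ring of Witt vectors of $\Fb$\\
$\varphi$ & the Frobenius automorphism of $W$\\
$\pi(X)$ & the number of primes up to $X$
\end{tabular}

\medskip

An element of $\cO_{K}$ is \emph{$y$-smooth} if it is non-zero and all its prime ideal factors have norm at most $y$. We call $p$ \emph{good} if it is unramified in $K$ and does not divide $h_{K}$. A good prime is unramified in $E$, and for each such prime we fix an embedding $\cO_{E} \hookrightarrow W$, which we treat as an inclusion.

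\section{Algebraic preliminaries}\label{sec:prelims}

\subsection{An elimination lemma}
Let $\lambda=(\lambda_{1},\ldots,\lambda_{d})$ be variables. The \emph{length} of a polynomial in $E[\lambda]$ is the maximum, over all embeddings of $E$ into $\C$, of the sum of the absolute values of its coefficients. Length is subadditive and submultiplicative.

\begin{lemma}\label{lem:elimination}
Let $\cM$ be a matrix with $D$ columns whose entries are forms of degree $\delta \geq 1$ in $\cO_{E}[\lambda]$, of length at most $\exp(h)$. Suppose that $\cM$ has rank $D$ at every point of $\C^{d} \setminus \{0\}$. Let $\mathcal{P}$ be a set of good primes such that, for each $p \in \mathcal{P}$, the reduction of $\cM$ has rank at most $D/2$ at some point of $\Fb^{\,d} \setminus \{0\}$. Then
\[
\sum_{p \in \mathcal{P}} \log p \ll \delta^{d-1}(h+\log D).
\]
\end{lemma}

\begin{proof}
The $D \times D$ minors of $\cM$ are forms of degree $\delta D$ with no common non-trivial zero. Hence $d$ general linear combinations of them form a regular sequence, and the quotient by this sequence vanishes in degrees greater than $d(\delta D-1)$. Put $\nu=d\delta D$. The space of forms of degree $\nu$ over $E$, which has dimension $r \leq (2\nu)^{d-1}$, therefore has a basis $\Phi_{1},\ldots,\Phi_{r}$ in which each element is the product of a monomial and a minor. Let $\Delta \in \cO_{E} \setminus \{0\}$ be the determinant of this basis with respect to the monomials. Each $\Phi_{i}$ has length at most $D!\exp(hD)$, and so
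\begin{equation}\label{eq:upper}
\log |N_{E/\Q}(\Delta)| \leq [E:\Q]\, rD(h+\log D) \ll \delta^{d-1}D^{d}(h+\log D).
\end{equation}

Now let $p \in \mathcal{P}$. A change of variables in $\GL_{d}(W)$ multiplies $\Delta$ by a unit of $W$, so we may suppose that the rank drops at $(1,0,\ldots,0)$. Set $\lambda_{1}=1$ and let $\fm$ be the ideal $(p,\lambda_{2},\ldots,\lambda_{d})$ of $W[\lambda_{2},\ldots,\lambda_{d}]$. Put $w=\lceil D/2 \rceil$. There is a matrix $B \in \GL_{D}(W)$ such that $w$ of the columns of $\cM B$ have all their entries in $\fm$. Thus every $D \times D$ minor of $\cM$ lies in $\fm^{w}$, and so does every $\Phi_{i}$. It follows that if $\beta \in \Z_{\geq 0}^{d-1}$ and $|\beta|<w$, then the coefficient of the monomial with exponent $\beta$ in each $\Phi_{i}$ is divisible by $p^{w-|\beta|}$. Since $w \leq \nu$, the valuation of $\Delta$ in $W$ is at least
\[
\sum_{|\beta|<w}(w-|\beta|)=\binom{w+d-1}{d} \geq \frac{D^{d}}{2^{d}\,d!}.
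\]
The same lower bound holds for the $p$-adic valuation of $N_{E/\Q}(\Delta)$. Summing over $p$ and comparing with \eqref{eq:upper} gives the result.
\end{proof}

\subsection{A zero estimate}
Let $\Theta$ be a finite subset of $\C$ and let $\Omega$ be the universal cover of $\C \setminus \Theta$, with coordinate $t$. Fix a branch of $\log(t-\theta)$ on $\Omega$ for each $\theta \in \Theta$. For $n \geq 1$, let $\mathcal{R}_{n}$ be the space of functions on $\Omega$ that are polynomials in these logarithms with coefficients in $\C[t]$ of degree less than $n$.

\begin{lemma}\label{lem:zero}
Let $V \neq 0$ be a subspace of $\mathcal{R}_{n}$ of dimension at most $\rho$ that is stable under deck transformations. Let $\cA$ be a finite subset of $\C \setminus \Theta$. Suppose that for each $a \in \cA$, some non-zero element of $V$ vanishes to order at least $n$ at a point above $a$. Then
\[
|\cA|(n-\rho) \leq \rho n+|\Theta|\rho^{2}.
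\]
\end{lemma}

\begin{proof}
Let $r=\dim V$ and let $\omega \neq 0$ be the Wronskian of a basis of $V$. A deck transformation adds a constant to each logarithm, and so it acts unipotently on $V$. Hence $\omega$ is a single-valued holomorphic function on $\C \setminus \Theta$.

Let $\varepsilon>0$. In any sector of bounded angle, the $k$th derivative of an element of $\mathcal{R}_{n}$ is $O(|t-\theta|^{-k-\varepsilon})$ near $\theta \in \Theta$ and $O(|t|^{n-1+\varepsilon})$ near $\infty$, with constants depending on these data. Therefore $\omega$ is a rational function, with a pole of order at most $r(r-1)/2$ at each $\theta$ and at most $r(n-1)$ at $\infty$. It thus has at most $\rho n+|\Theta|\rho^{2}$ zeros, counted with multiplicity.

A change of basis multiplies $\omega$ by a non-zero constant. Given $a \in \cA$, choose a basis containing a function that vanishes to order at least $n$ above $a$. This shows that $\omega$ vanishes at $a$ to order at least $n-r+1$, and the result follows.
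\end{proof}

\section{Fermat quotients and $p$-ramified extensions}\label{sec:fermat}

\subsection{A criterion from class field theory}
A subset of a pro-$p$ group generates it if and only if it generates its abelianisation. The following definition is therefore independent of the choice of Frobenius elements within their conjugacy classes.

\begin{definition}
We let $y_{K}(p)$ be the least integer $y \geq 2$ such that $G_{p}$ is generated by the elements $\Frob_{\fq}$, where $\fq \nmid p$ runs over the primes of $K$ of norm at most $y$.
\end{definition}

\begin{lemma}\label{lem:cft}
Let $p$ be good and let $2 \leq y<p$. Then $y_{K}(p)>y$ if and only if there is a non-zero homomorphism $\chi:U_{p} \rightarrow \F_{p}$ that vanishes on all $y$-smooth elements of $\cO_{K}$.
\end{lemma}

\begin{proof}
Let $S$ be the set of primes of norm at most $y$; none of them lies above $p$. We have $y_{K}(p)>y$ if and only if the maximal abelian pro-$p$ extension of $K$ that is unramified outside $p$ and completely split at $S$ is non-trivial. Since $p \nmid 2h_{K}$, class field theory identifies the Galois group of this extension with the maximal pro-$p$ quotient of $U_{p}/\overline{\cO_{K,S}^{\times}}$. It remains to note that every $S$-unit is a quotient of two $y$-smooth integers.
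\end{proof}

\subsection{Fermat quotients}
For $x \in W^{\times}$ we have $x^{p}/\varphi(x) \in 1+pW$. Hence
\[
q(x):=\frac{1}{p}\left(\frac{x^{p}}{\varphi(x)}-1\right) \bmod p
\]
defines a homomorphism $q:W^{\times} \rightarrow \Fb$. If $p$ is good, then each $\sigma_{i}$ extends to a ring homomorphism $\cO_{K} \otimes \Z_{p} \rightarrow W$. Moreover, there is a permutation $\tau_{p}$ of $\{1,\ldots,d\}$ such that
\begin{equation}\label{eq:tau}
\varphi \circ \sigma_{i}=\sigma_{\tau_{p}(i)}.
\end{equation}

\begin{lemma}\label{lem:basis}
If $p$ is good, then the maps $q \circ \sigma_{1},\ldots,q \circ \sigma_{d}$ form an $\Fb$-basis of $\mathrm{Hom}(U_{p},\Fb)$.
\end{lemma}

\begin{proof}
As $p$ is odd and unramified, $U_{p}/U_{p}^{p}$ has dimension $d$ over $\F_{p}$, so it suffices to prove linear independence. For $z \in \cO_{K}$ we have $q(\sigma_{i}(1+pz))=-\sigma_{i}(z)^{p}$ in $\Fb$. The maps $z \mapsto \sigma_{i}(z)^{p}$ are distinct ring homomorphisms $\cO_{K} \rightarrow \Fb$, and so are linearly independent.
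\end{proof}

\subsection{Truncated logarithms}
For $\theta \in W$ and $a \in \Z$ we put
\[
b_{\theta}(t):=\frac{(t-\theta)^{p}-t^{p}+\varphi(\theta)}{p} \in W[t],
\qquad
\eta_{a}(s):=\frac{(a+s)^{p}-s^{p}-a}{p} \in \Z[s].
\]
Both polynomials have degree less than $p$. The series $\log(1+s)$ makes sense in $\Fb[s]/(s^{p})$, and we use it in this way below.

\begin{lemma}\label{lem:jet}
Suppose that $x=a-\theta$ is a unit of $W$. Then in $\Fb[s]/(s^{p})$ we have
\[
b_{\theta}(a+s)=\varphi(x)\bigl(q(x)+\log(1+s/x)\bigr)-\eta_{a}(s).
\]
\end{lemma}

\begin{proof}
We have $b_{\theta}(a+s)+\eta_{a}(s)=((x+s)^{p}-s^{p}-\varphi(x))/p$. Modulo $p$, the constant term of this polynomial is $\varphi(x)q(x)$. For $0<k<p$, the coefficient of $s^{k}$ is $p^{-1}\binom{p}{k}x^{p-k} \equiv (-1)^{k-1}\varphi(x)/(kx^{k})$.
\end{proof}

\section{Smooth integers}\label{sec:smooth}

\subsection{A bound for all primes}

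\begin{lemma}\label{lem:smooth}
Let $0<\varepsilon<1$ and put $A=2d/\varepsilon$. If $H$ is large in terms of $K$ and $\varepsilon$, then at least $H^{d-\varepsilon}$ elements $x \in \cO_{K}$ with $\|x\| \leq H$ are $(\log H)^{A}$-smooth.
\end{lemma}

\begin{proof}
Put $z=(\log H)^{A}$. By the prime ideal theorem for ideal classes, the number $r$ of principal prime ideals of norm at most $z$ satisfies $r \geq c_{1}z/\log z$ for some $c_{1}>0$. By Dirichlet's unit theorem there is a constant $c_{2} \geq 1$ such that every non-zero principal ideal $\mathfrak{a}$ has a generator $x$ with $\|x\| \leq c_{2}(N\mathfrak{a})^{1/d}$. Let $k=\lfloor d\log(H/c_{2})/\log z \rfloor$. Then any product of $k$ of our prime ideals has a generator with $\|x\| \leq H$. The number of distinct products is at least
\[
\left(\frac{r}{k}\right)^{k} \geq \left(\frac{c_{1}z}{d\log H}\right)^{k}=H^{d(1-1/A)+o(1)}=H^{d-\varepsilon/2+o(1)}. \qedhere
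\]
\end{proof}

The next result is proved by Lenstra's argument \cite{Lenstra}.

\begin{prop}\label{prop:all-p}
If $p$ is large then $y_{K}(p) \leq (\log p)^{8d+1}$.
\end{prop}

\begin{proof}
Put $H=p^{2}/3$ and $y=(\log H)^{8d}$, and suppose that $y_{K}(p)>y$. Let $\chi$ be as in Lemma \ref{lem:cft}. An element of $U_{p}$ congruent to $1$ modulo $p^{2}$ is a $p$th power, so $\chi$ factors through $(\cO_{K}/p^{2})^{\times}$. Its kernel there has fewer than $p^{2d-1}$ elements. On the other hand, Lemma \ref{lem:smooth} with $\varepsilon=1/4$ gives $\gg p^{2d-1/2}$ elements of $\cO_{K}$ that are $y$-smooth and satisfy $\|x\| \leq H$. These are distinct modulo $p^{2}$, because a non-zero multiple $x$ of $p^{2}$ has $\|x\| \geq p^{2}$. This is a contradiction for large $p$.
\end{proof}

\subsection{Grids of smooth integers}
For the rest of the article we put
\[
N:=d+3, \qquad A_{1}:=8d(N+1).
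\]
We call a tuple $(\theta_{0},\ldots,\theta_{N})$ in $\cO_{K}$ \emph{separated} if the $d(N+1)$ numbers $\sigma_{i}(\theta_{j})$ are distinct. Equivalently, each $\theta_{j}$ generates $K$ and no two of them are conjugate over $\Q$.

\begin{prop}\label{prop:grid}
For every large integer $H$ there are a separated tuple $(\theta_{0},\ldots,\theta_{N})$ with $\|\theta_{j}\| \leq 2H$ and a set $\cA \subseteq \{1,\ldots,H\}$ with $|\cA| \geq H^{1/2}$, such that $a-\theta_{j}$ is $(\log H)^{A_{1}}$-smooth for all $a \in \cA$ and all $j$.
\end{prop}

\begin{proof}
Let $\mathcal{S}$ be the set of smooth integers given by Lemma \ref{lem:smooth} with $\varepsilon=1/(4N+4)$, and let $\mathcal{B}=\{\theta \in \cO_{K}:\|\theta\| \leq 2H\}$. Then $|\mathcal{B}| \ll H^{d}$, and $a-\mathcal{S} \subseteq \mathcal{B}$ for $1 \leq a \leq H$. Only $O(H^{d/2})$ elements of $\mathcal{B}$ lie in a proper subfield of $K$, and each element has at most $d$ conjugates. Hence for each $a$ there are at least $(H^{d-\varepsilon}/2)^{N+1}$ separated tuples with entries in $a-\mathcal{S}$. Averaging over $\mathcal{B}^{N+1}$, we find a separated tuple that occurs for $\gg H^{1-(N+1)\varepsilon}=H^{3/4}$ values of $a$.
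\end{proof}

\section{Statement of the main theorem and corollary}\label{sec:statement}

\subsection{The main results}

\begin{theorem}\label{thm:main}
Let $K$ be a number field of degree $d$ and put $c=1/(82d^{2})$. There is a constant $C$, depending only on $K$, such that for all $X,y \geq 2$ we have
\[
\#\{p \leq X:y_{K}(p)>y\} \leq C\,\pi(X)\exp(-y^{c}).
\]
\end{theorem}

\begin{corollary}\label{cor:moments}
Let $K$ be a number field.
\begin{enumerate}
\item For every $k \geq 1$ we have $\sum_{p \leq X}y_{K}(p)^{k} \ll_{k} \pi(X)$.
\item If $f(p) \rightarrow \infty$ as $p \rightarrow \infty$, then $y_{K}(p) \leq f(p)$ for a set of primes of density one.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{thm:main} because $\sum_{y \geq 2}(y+1)^{k}\exp(-y^{c})$ converges. For the second, the primes with $y_{K}(p)>f(p)$ have upper density at most $C\exp(-y^{c})$ for every $y$.
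\end{proof}

\subsection{A reduction step}
We shall prove the following estimate in \S \ref{sec:char-p} and \S \ref{sec:char-0}.

\begin{prop}\label{prop:dyadic}
Let $m$ be a large integer, let $y \geq (\log m)^{A_{1}+1}$ and let $M \geq \max(y,m^{2N+1})$. Then
\[
\sum_{\substack{M<p \leq 2M\\ y_{K}(p)>y}}\log p \ll \frac{M}{m}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:dyadic}]
By enlarging $C$ we may assume that $y$ is large. We may also assume that some $p \leq X$ has $y_{K}(p)>y$. Such a prime is large, so Proposition \ref{prop:all-p} gives $y \leq (\log X)^{8d+1}$.

Put $m=\lfloor \exp(y^{c}) \rfloor$. Both $A_{1}+1$ and $8d+1$ are at most $41d^{2}=1/(2c)$, so
\[
(\log m)^{A_{1}+1} \leq y \quad \text{and} \quad m \leq \exp(\sqrt{\log X}).
\]
Hence Proposition \ref{prop:dyadic} applies to every $M \geq \sqrt{X}$. Summing over the values $M=2^{i}\sqrt{X}<X$, we see that the number of primes to be counted is
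\[
\ll \sqrt{X}+\frac{X}{m\log X} \ll \pi(X)\exp(-y^{c}). \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}: working in characteristic $p$}\label{sec:char-p}

\subsection{Setup and notation}
Let $m$, $y$ and $M$ be as in Proposition \ref{prop:dyadic}. Since $m$ is large, every prime $p>M$ is good. We put
\[
\mu:=\binom{m+N-1}{N-1}, \quad
\rho:=2dm\binom{m+N+1}{N+1}, \quad
n:=\left\lceil \frac{16dmM}{\mu} \right\rceil, \quad
D:=n\mu.
\]
Then $\mu \asymp m^{N-1}$ and $\rho \asymp m^{N+2}$, while
\begin{equation}\label{eq:size-n}
n \asymp Mm^{2-N}=Mm^{-d-1}.
\end{equation}
In particular $n \gg m^{N+3}$, so for large $m$ we have
\begin{equation}\label{eq:parameters}
\mu \geq 4, \qquad d(N+1)\rho<n \leq M.
\end{equation}

Apply Proposition \ref{prop:grid} with $H=(4\rho+d)^{2}$. As $\log H \ll \log m$, we have $(\log H)^{A_{1}} \leq y$. We obtain a separated tuple $(\theta_{0},\ldots,\theta_{N})$ and a set $\cA$, which we may take to have exactly $4\rho+d$ elements, such that every $a-\theta_{j}$ is $y$-smooth. Write
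\[
\theta_{ij}:=\sigma_{i}(\theta_{j}), \qquad
f_{j}(u):=\prod_{i=1}^{d}(u-\theta_{ij}) \in \Z[u], \qquad
f_{ij}(u):=\frac{f_{j}(u)}{u-\theta_{ij}}.
\]
For $a \in \cA$ we put $F_{a}:=\prod_{j=0}^{N}f_{j}(a)$. This is a non-zero integer with no prime factor greater than $y$.

\subsection{The interpolation matrices}
Let $\tau$ be a permutation of $\{1,\ldots,d\}$. For $0 \leq j \leq N$ and $a \in \cA$ we define
\[
g_{j}(u):=\sum_{i=1}^{d}\lambda_{i}f_{\tau(i)j}(u), \qquad
L_{j,a}(s):=\sum_{i=1}^{d}\lambda_{i}\log\left(1+\frac{s}{a-\theta_{ij}}\right),
\]
and for $1 \leq j \leq N$ we define
\begin{equation}\label{eq:Z}
Z_{j,a}(s):=g_{0}(a)f_{j}(a)L_{j,a}(s)-g_{j}(a)f_{0}(a)L_{0,a}(s).
\end{equation}
The coefficients of the power series $Z_{j,a}$ are quadratic forms in $E[\lambda]$.

We now define a matrix $\cM_{\tau}$. Its rows are indexed by the pairs $(a,k)$ with $a \in \cA$ and $0 \leq k<n$. Its columns are indexed by the pairs $(e,\gamma)$ with $0 \leq e<n$ and $\gamma \in \Z_{\geq 0}^{N}$ such that $|\gamma|=m$, so there are $D$ of them. Let $\ell_{n}$ be the least common multiple of $1,\ldots,n$. The entry in row $(a,k)$ and column $(e,\gamma)$ is
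\begin{equation}\label{eq:entry}
\ell_{n}^{\,m}F_{a}^{\,k} \cdot \Bigl(\text{the coefficient of $s^{k}$ in } (a+s)^{e}\prod_{j=1}^{N}Z_{j,a}(s)^{\gamma_{j}}\Bigr).
\end{equation}
Note that $\cM_{\tau}$ does not depend on $p$.

\begin{lemma}\label{lem:height}
The entries of $\cM_{\tau}$ are forms of degree $2m$ in $\cO_{E}[\lambda]$ of length at most $\exp(O(mn))$.
\end{lemma}

\begin{proof}
The factor $F_{a}^{\,k}$ in \eqref{eq:entry} amounts to replacing $s$ by $F_{a}s$. Each $a-\theta_{ij}$ divides $F_{a}$ in $\cO_{E}$, and all its conjugates have absolute value at most $3H$. Hence for $r \geq 1$, the coefficient of $s^{r}$ in $Z_{j,a}(F_{a}s)$ lies in $r^{-1}\cO_{E}[\lambda]$ and has length at most $H^{O(r)}$. The constant term is zero. The product in \eqref{eq:entry} has $m$ such factors, so $\ell_{n}^{\,m}$ clears all denominators in degrees less than $n$.

The coefficients of $(a+F_{a}s)^{e}$ are integers of absolute value at most $H^{O(n)}$. Expanding the product, we find that each entry has length at most $\ell_{n}^{\,m}n^{m}H^{O(n)}$. The claim follows because $\log \ell_{n} \ll n$ and $\log H \ll \log m$.
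\end{proof}

\subsection{The rank modulo an exceptional prime}

\begin{prop}\label{prop:rank-p}
Suppose that $M<p \leq 2M$ and $y_{K}(p)>y$. Let $\tau=\tau_{p}$. Then the reduction of $\cM_{\tau}$ has rank at most $D/2$ at some point of $\Fb^{\,d} \setminus \{0\}$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:cft} and \ref{lem:basis} there is a point $\lambda \in \Fb^{\,d} \setminus \{0\}$ such that
\begin{equation}\label{eq:relation}
\sum_{i=1}^{d}\lambda_{i}\,q(a-\theta_{ij})=0 \qquad (a \in \cA,\ 0 \leq j \leq N).
\end{equation}
We specialise all our polynomials and series at this point. This is legitimate modulo $s^{p}$, because $p>y$ implies that $p \nmid F_{a}$. For $0 \leq j \leq N$ put
\[
Y_{j}(t):=\sum_{i=1}^{d}\lambda_{i}\,f_{\tau(i)j}(t^{p})\,b_{\theta_{ij}}(t) \in \Fb[t].
\]
This polynomial has degree less than $dp$.

Let $a \in \cA$. In $\Fb[s]/(s^{p})$ we have $(a+s)^{p}=a$. Moreover, \eqref{eq:tau} gives
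\[
f_{\tau(i)j}(a)\,\varphi(a-\theta_{ij})=f_{j}(a)
\]
for every $i$. Hence Lemma \ref{lem:jet} and \eqref{eq:relation} show that
\[
Y_{j}(a+s) \equiv f_{j}(a)L_{j,a}(s)-g_{j}(a)\eta_{a}(s) \bmod s^{p}.
\]
To remove the term $\eta_{a}$, which depends on $p$, we put
\[
T_{j}(t):=g_{0}(t^{p})Y_{j}(t)-g_{j}(t^{p})Y_{0}(t) \qquad (1 \leq j \leq N).
\]
Then $\deg T_{j}<2dp$, and by \eqref{eq:Z} we have
\[
T_{j}(a+s) \equiv Z_{j,a}(s) \bmod s^{p} \qquad \text{for all } a \in \cA.
\]

Consider the linear map that sends $P \in \Fb[t]$ to the vector whose $(a,k)$-entry is $\ell_{n}^{\,m}F_{a}^{\,k}$ times the coefficient of $s^{k}$ in $P(a+s)$. Since $n \leq M<p$, it sends $t^{e}\prod_{j}T_{j}(t)^{\gamma_{j}}$ to column $(e,\gamma)$ of the specialised matrix. All these polynomials have degree less than $n+2dmp$. By \eqref{eq:parameters} and the definition of $n$, the rank is therefore at most
\[
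n+4dmM \leq \frac{n\mu}{4}+\frac{n\mu}{4}=\frac{D}{2}. \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}: working in characteristic zero}\label{sec:char-0}

\subsection{The rank over $\C$}

\begin{prop}\label{prop:rank-0}
For every permutation $\tau$, the matrix $\cM_{\tau}$ has rank $D$ at every point $\lambda \in \C^{d} \setminus \{0\}$.
\end{prop}

\begin{proof}
Suppose not, and specialise at a point $\lambda$ where the rank is smaller. Then there is a non-zero polynomial $P \in \C[t,z_{1},\ldots,z_{N}]$, of degree less than $n$ in $t$ and homogeneous of degree $m$ in $z$, such that
\begin{equation}\label{eq:vanishing}
P(a+s,Z_{1,a}(s),\ldots,Z_{N,a}(s)) \equiv 0 \bmod s^{n} \qquad \text{for all } a \in \cA.
\end{equation}
Let $Q(t,u,w)$, where $w=(w_{0},\ldots,w_{N})$, be the polynomial obtained from $P$ by substituting
\[
z_{j}=g_{0}(u)f_{j}(u)w_{j}-g_{j}(u)f_{0}(u)w_{0}.
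\]
It has degree less than $2dm$ in $u$ and total degree at most $m$ in $w$.

We use the notation of Lemma \ref{lem:zero} with $\Theta=\{\theta_{ij}\}$. Put
\[
L_{j}(t):=\sum_{i=1}^{d}\lambda_{i}\log(t-\theta_{ij}), \qquad L:=(L_{0},\ldots,L_{N}).
\]
Let $V \subseteq \mathcal{R}_{n}$ be the span of the functions $Q(t,u,L(t)+v)$ with $u \in \C$ and $v \in \C^{N+1}$. A deck transformation changes $L$ by a constant vector, and so preserves $V$. Expanding in monomials in $u$ and $v$ shows that $\dim V \leq \rho$.

Choose $i$ with $\lambda_{i} \neq 0$. As our tuple is separated, $g_{0}(\theta_{\tau(i)0}) \neq 0$. Thus $g_{0}$ is a non-zero polynomial of degree less than $d$, and the set
\[
\cA':=\{a \in \cA:g_{0}(a) \neq 0\}
\]
has at least $4\rho$ elements. It is disjoint from $\Theta$ because $F_{a} \neq 0$.

Let $a \in \cA'$ and choose a point $\tilde{a} \in \Omega$ above it. Near $\tilde{a}$ we have $L_{j}(t)-L_{j}(\tilde{a})=L_{j,a}(t-a)$. By \eqref{eq:Z} and \eqref{eq:vanishing}, the function
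\[
\Psi_{a}(t):=Q(t,a,L(t)-L(\tilde{a})) \in V
\]
vanishes to order at least $n$ at $\tilde{a}$.

We claim that $\Psi_{a} \neq 0$. Since the points of $\Theta$ are distinct, continuation around $\theta_{ij}$ adds $\kappa:=2\pi\sqrt{-1}\,\lambda_{i} \neq 0$ to $L_{j}$ and fixes the other coordinates of $L$. So if $\Psi_{a}=0$, then for each $t$ the polynomial $Q(t,a,w)$ in $w$ vanishes on a translate of $\kappa\Z^{N+1}$, and hence is zero. But setting $w_{0}=0$ in $Q(t,a,w)$ gives $P$ with each $z_{j}$ replaced by $g_{0}(a)f_{j}(a)w_{j}$, and all these scalars are non-zero. This proves the claim.

Lemma \ref{lem:zero} now gives
\[
4\rho(n-\rho) \leq \rho n+d(N+1)\rho^{2}.
\]
By \eqref{eq:parameters}, the left-hand side is at least $2\rho n$ and the right-hand side is less than $2\rho n$. This is a contradiction.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:dyadic}]
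For each permutation $\tau$, let $\mathcal{P}_{\tau}$ be the set of primes $p$ with $M<p \leq 2M$, $y_{K}(p)>y$ and $\tau_{p}=\tau$. Lemma \ref{lem:height} and Propositions \ref{prop:rank-p} and \ref{prop:rank-0} show that Lemma \ref{lem:elimination} applies to $\cM_{\tau}$ and $\mathcal{P}_{\tau}$, with $\delta=2m$ and $h \ll mn$. We also have $\log D \ll mn$. Using \eqref{eq:size-n}, we obtain
\[
\sum_{p \in \mathcal{P}_{\tau}}\log p \ll m^{d}n \ll \frac{M}{m}.
\]
Summing over the $d!$ permutations proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{$\Z_{p}$-extensions}
If $K$ is not totally real then it has uncountably many $\Z_{p}$-extensions, and infinitely many primes may split completely in one of them. The following result treats them all at once.

\begin{theorem}\label{thm:Zp}
Let $K$ be a number field and let $\varepsilon>0$. There is a finite set $S$ of primes of $K$ such that the following statements hold for all $p$ outside a set of upper density at most $\varepsilon$, and for every $\Z_{p}$-extension $K_{\infty}/K$.
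\begin{enumerate}
\item Some prime $\fq_{0} \in S$ is inert in every layer of $K_{\infty}/K$.
\item For $\fq \in S$, let $a_{\fq} \in \Z_{p}$ be such that $x_{\fq}:=\Frob_{\fq}\Frob_{\fq_{0}}^{-a_{\fq}}$ acts trivially on $K_{\infty}$. Then the images of the $x_{\fq}$ generate both the $p$-ramified and the unramified Iwasawa module of $K_{\infty}$ over $\Z_{p}[[\Gal(K_{\infty}/K)]]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $y$ with $C\exp(-y^{c}) \leq \varepsilon$ and let $S$ be the set of primes of norm at most $y$. By Theorem \ref{thm:main} we may assume that $y_{K}(p) \leq y<p$. The group $\Gal(K_{\infty}/K) \simeq \Z_{p}$ is a quotient of $G_{p}$, so it is generated by the $\Frob_{\fq}$ with $\fq \in S$, and hence by one of them. This proves (1).

Let $J$ be the closed normal subgroup of $G_{p}$ generated by the $x_{\fq}$. Then $G_{p}/J$ is procyclic and surjects onto $\Gal(K_{\infty}/K)$, so $J$ is the kernel of $G_{p} \rightarrow \Gal(K_{\infty}/K)$. The abelianisation of this kernel is the $p$-ramified Iwasawa module, and the unramified Iwasawa module is a quotient of it. This proves (2).
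\end{proof}

\subsection{Algebraic tori}
Let $T$ be a torus over $\Q$. For all but finitely many $p$ it extends to a torus over $\Z_{p}$, and we then write $T^{1}(\Z_{p})$ for the kernel of $T(\Z_{p}) \rightarrow T(\F_{p})$.

\begin{theorem}\label{thm:tori}
Let $T$ be a torus over $\Q$ and let $\varepsilon>0$. There is a finitely generated subgroup $\Gamma$ of $T(\Q)$ whose closure in $T(\Q_{p})$ contains $T^{1}(\Z_{p})$ for all $p$ outside a set of upper density at most $\varepsilon$.
\end{theorem}

\begin{proof}
Let $K$ be a splitting field of $T$, of degree $d$, and choose $y$ and $S$ as in the previous proof. Suppose that $p$ is large in terms of $T$, $K$ and $y$, and that $y_{K}(p) \leq y$. By Lemma \ref{lem:cft}, the group $\cO_{K,S}^{\times}$ surjects onto $U_{p}/U_{p}^{p}$. Its closure in the abelian profinite group $U_{p}$ therefore contains the Sylow pro-$p$ subgroup. This proves the theorem for $\Res_{K/\Q}\mathbb{G}_{m}$, and hence for
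\[
T':=\Res_{K/\Q}(T_{K}) \simeq (\Res_{K/\Q}\mathbb{G}_{m})^{\dim T}.
\]
The composite of the inclusion $T \rightarrow T'$ and the norm $T' \rightarrow T$ is the $d$th power map, which is bijective on $T^{1}(\Z_{p})$. So the norm maps $(T')^{1}(\Z_{p})$ onto $T^{1}(\Z_{p})$, and we may take $\Gamma$ to be the image of $(\cO_{K,S}^{\times})^{\dim T}$.
\end{proof}

\end{document}
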